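\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HFhat}{\widehat{\mathit{HF}}}
\newcommand{\HFKhat}{\widehat{\mathit{HFK}}}
\newcommand{\HFKm}{\mathit{HFK}^-}
\newcommand{\CFD}{\widehat{\mathit{CFD}}}
\newcommand{\bgamma}{\boldsymbol{\gamma}}
\DeclareMathOperator{\Ord}{Ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title[Conway mutation preserves $\tau$]{Conway mutation preserves the concordance invariant $\tau$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ozsv\'ath--Szab\'o invariant $\tau$, the height at which the immersed curve of a knot first meets the line of pegs, is preserved by Conway mutation. The same is true of every integer-valued concordance homomorphism that is bounded by the slice genus and does not see the orientation of the knot. This includes the instanton invariant $\tau^\sharp$ and the rescaled values $\frac n2\Upsilon(\frac2n)$, and it gives a new proof for Rasmussen's invariant over any field. The reason is that the difference of two mutants is one saddle away from a link that is isotopic to its mirror image. It follows that the connected sum of two Conway knots has slice genus one. For mutants of torsion order one, such as those with unknotting number one, we show that the entire multicurves agree. All corresponding satellites of such knots therefore have knot Floer homology of the same dimension.
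\end{abstract}

\maketitle

\section{Introduction}

Conway mutation cuts a two-string tangle out of a knot, rotates it by $\pi$, and glues it back. Knot Floer homology can detect this operation. Ozsv\'ath and Szab\'o showed that it separates the Conway knot from the Kinoshita--Terasaka knot \cite{OS-mutation}. Mutation can also change the concordance class of a knot \cite{KL,Piccirillo}. One is led to ask whether it can change the most widely used concordance invariant of the theory, the homomorphism $\tau$ of Ozsv\'ath--Szab\'o and Rasmussen \cite{OS-tau,Rasmussen-thesis}. The purpose of this paper is to show that it cannot.

\subsection{Mutation and the height of a curve}
Hanselman, Rasmussen and Watson showed that the bordered Floer invariant of a manifold with torus boundary is a collection of immersed curves with local systems in a punctured torus, and that gluing corresponds to intersecting curves \cite{HRW}. For the exterior of a knot $K\subset S^3$, this multicurve $\bgamma_K$ lifts to a cylinder with a vertical line of pegs at half-integer heights. One component wraps around the cylinder, and $\tau(K)$ is the height at which it first crosses the line of pegs.

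\begin{theorem}\label{thm:tau}
If $K$ and $K'$ are knots in $S^3$ related by a Conway mutation, then $\tau(K)=\tau(K')$.
\end{theorem}

In this picture, taking the mirror image reflects the curve and negates its height. We will see that the curve of $K'\#-K$ has height within one of the height of its own reflection. Its height therefore lies between the pegs at $-\frac12$ and $\frac12$, and so it is zero.

\subsection{A cobordism of genus one}
The comparison with the reflection comes from the following statement. A mutation is \emph{positive} if it respects the orientations of the strands of the tangle. We write $J^r$ for the reverse of $J$, and $-J$ for its reversed mirror image.

\begin{theorem}\label{thm:genus}
Let $K'$ be a Conway mutant of $K$, and set $J=K'\#-K$. If the mutation is positive then $g_4(J\#J)\le1$. Otherwise $g_4(J\#J^r)\le 1$.
\end{theorem}

This applies well beyond knot Floer homology.

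\begin{theorem}\label{thm:general}
Let $\phi$ be a real-valued homomorphism on the smooth concordance group, with $|\phi(J)|\le g_4(J)$ and $\phi(J^r)=\phi(J)$ for all knots $J$. Then
\[
|\phi(K)-\phi(K')|\le \tfrac12
\]
for all Conway mutants $K$ and $K'$. In particular, if $\phi$ takes values in $\Z$ then it is invariant under mutation. For positive mutations the hypothesis $\phi(J^r)=\phi(J)$ may be dropped.
\end{theorem}

\subsection{Relation with earlier work}
The closest earlier results use immersed curves in the four-punctured sphere. Zibrowius proved that $\delta$-graded knot Floer homology is invariant under mutation \cite{Zibrowius}, as conjectured by Baldwin and Levine \cite{BL}. This determines $\tau$ for thin knots. It does not determine $\tau$ in general, because $\tau$ depends on differentials that the group $\HFKhat$ does not record. Kotelskiy, Watson and Zibrowius proved that Rasmussen's invariant is preserved by mutation over every field \cite{KWZ}, using the structure of Bar-Natan homology for tangles. We are not aware of an earlier proof of the corresponding statement for $\tau$.

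The construction behind Theorem \ref{thm:genus}, in which a tangle is cancelled against its mirror image, is the classical one that shows that symmetric unions \cite{KT} are slice. What we add is the observation that the link left over after the cancellation is amphichiral. This gains the factor of two that makes the genus bound decisive.

\subsection{Immediate consequences}
Write $\Upsilon$ for the invariant of Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}, and $\tau^\sharp$ for the instanton invariant of Baldwin and Sivek \cite{BS}. Write $s_k$ for Rasmussen's invariant over a field $k$ \cite{Rasmussen-s,LS}.

\begin{corollary}\label{cor:list}
If $K$ and $K'$ are Conway mutants, then $\tau^\sharp(K)=\tau^\sharp(K')$ and $s_k(K)=s_k(K')$ for every field $k$. Moreover,
\[
\Upsilon_K(\tfrac2n)=\Upsilon_{K'}(\tfrac2n)\quad\text{for all integers } n\ge2,
\qquad
|\Upsilon_K(t)-\Upsilon_{K'}(t)|\le \tfrac t2\quad\text{for all } t\in[0,1].
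\]
\end{corollary}

The statement for $s_k$ is the theorem of \cite{KWZ}. Taking $n=2$ shows that $\upsilon=\Upsilon(1)$ is invariant under mutation.

The bound in Theorem \ref{thm:genus} is sharp, as the best known pair of mutants shows.

\begin{corollary}
The Conway knot $C$ satisfies $g_4(C\#C)=1$.
\end{corollary}

\begin{proof}
The Conway knot is a positive mutant of the Kinoshita--Terasaka knot, which is slice; see \cite{Piccirillo}. The knot $J$ of Theorem \ref{thm:genus} is therefore concordant to $C$, and $g_4(C\#C)\le1$. The knot $C\#C$ is not slice, since $C$ has infinite order in the concordance group \cite{DKLT,GP}.
\end{proof}

\subsection{Curves with short arcs}
The \emph{torsion order} $\Ord(K)$ is the least $n\ge 0$ such that $U^n$ annihilates the torsion submodule of $\HFKm(K)$. When it is at most one, the height and the number of generators determine the whole multicurve.

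\begin{theorem}\label{thm:short}
Let $K$ and $K'$ be Conway mutants with $\Ord(K)\le1$ and $\Ord(K')\le1$. This holds, for example, whenever $K$ has unknotting number one. Then $\bgamma_K$ and $\bgamma_{K'}$ agree as multicurves in the punctured torus. Consequently,
\[
\dim\HFhat(E_K\cup_hM)=\dim\HFhat(E_{K'}\cup_hM)
\qquad\text{and}\qquad
\dim\HFKhat(P(K))=\dim\HFKhat(P(K'))
\]
for every manifold $M$ with torus boundary, every gluing map $h$, and every pattern $P$.
\end{theorem}

Here $E_K$ is the exterior of $K$, and the boundaries of $E_K$ and $E_{K'}$ are identified using meridians and Seifert longitudes. Satellites of mutants are a basic source of genus two mutants \cite{DGST}. Theorem \ref{thm:short} thus confirms, for this family, the expectation of Moore and Starkston that genus two mutation preserves $\dim\HFKhat$ \cite{MS}.

The curves play different roles in Theorems \ref{thm:tau} and \ref{thm:short}. The first uses only formal properties of the height, which is why it extends to Theorem \ref{thm:general}. The second needs both the normal form and the pairing theorem of \cite{HRW}. Neither argument controls, for general knots, the direction in which the curve turns after its first crossing. This direction is Hom's invariant $\varepsilon$, and we leave the following question open.

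\begin{question}
Does Conway mutation preserve $\varepsilon$? Does it preserve $\Upsilon(t)$ for all $t$?
\end{question}

\subsection*{Organization}
Section \ref{sec:curves} collects the facts about curves that we use. Section \ref{sec:double} constructs the cobordism and proves Theorem \ref{thm:genus}. Section \ref{sec:applications} proves the remaining results.

\subsection*{Conventions and coefficients}
Manifolds and surfaces are smooth and oriented. For a pair $(M,L)$, we write $-(M,L)$ for the pair with both orientations reversed, and $(M,L^r)$ for the pair with only the orientation of $L$ reversed. Heegaard Floer groups have coefficients in $\F=\Z/2\Z$.

\section{Knot invariants as immersed curves}\label{sec:curves}

We use two theorems from \cite{HRW}. The first says that the type D structure $\CFD(M)$ of a manifold with torus boundary is equivalent to a multicurve with local systems in the punctured boundary torus, and that each of the two determines the other. The second says that $\HFhat(M_0\cup_hM_1)$ is the intersection Floer homology of the two multicurves.

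For a knot exterior, the multicurve can be read from the knot Floer complex. This is explained in \cite[Section 4]{HRW2} and rests on \cite[Chapter 11]{LOT}; a summary in the form we need is in \cite[Section 2]{HLP}. Let $C(K)$ be a reduced knot Floer complex over $\F[U,V]$. Lift $\bgamma_K$ to the cylinder $(\R/\Z)\times\R$, with pegs at the points $(0,n+\frac12)$ for $n\in\Z$. Pull it tight, so that it meets the line $\{0\}\times\R$ minimally. A crossing between the pegs at heights $a-\frac12$ and $a+\frac12$ is said to have \emph{height} $a$. Crossings and arcs are counted with the rank of their local system.

\begin{enumerate}
\item[(C1)] The crossings of height $a$ give a basis for $C(K)$ in Alexander grading $a$. An arc that stays on the right of the line and passes $\ell$ pegs has \emph{length} $\ell$, and contributes a term $U^\ell$ to the differential. An arc of length $\ell$ on the left contributes $V^\ell$. These terms give the whole differential modulo $UV$. A local system multiplies the term of one arc by an invertible matrix over $\F$.
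\item[(C2)] The right arcs of length $\ell$ correspond to the summands $\F[U]/U^\ell$ of $\HFKm(K)=H_*(C(K)/V)$. There are equally many left arcs of length $\ell$.
\item[(C3)] Exactly one component wraps around the cylinder, and its local system is trivial. Followed from the far side of the cylinder, moving to the right, it first meets the line of pegs at height $\tau(K)$.
\item[(C4)] If $C(K)/UV$ has a basis that is simplified for the $U$-arrows and the $V$-arrows at once, then $\CFD(E_K)$ is determined, as an ungraded type D structure, by these arrows and by $\tau(K)$.
\end{enumerate}

The height $\tau$ is a homomorphism from the concordance group to $\Z$, and $|\tau(K)|\le g_4(K)$ \cite{OS-tau}. The knot Floer complex of $K^r$ is homotopy equivalent to that of $K$, so $\tau(K^r)=\tau(K)$.

\section{Doubling a tangle}\label{sec:double}

\subsection{Mutation}\label{sub:mutation}
Let $S\subset S^3$ be a sphere that meets $K$ transversely in four points. It decomposes the knot into two tangles,
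\[
(S^3,K)=(B_0,A)\cup(B_1,T).
\]
Let $\mu$ be an orientation-preserving involution of $S$ that permutes the four points and fixes none of them. The mutant $K'$ is obtained by regluing the two balls by $\mu$.

A fixed-point-free involution of a four-element set preserves each of the three partitions of that set into pairs. Applying this to the pairing of the points by the strands of $T$ shows that $K'$ is again a knot. Applying it to the partition into incoming and outgoing points shows that $\mu$ either preserves both of these pairs or exchanges them. In the first case the mutation is positive, and we set $T'=T$. In the second case we set $T'=T^r$. In both cases
\[
(S^3,K')=(B_0,A)\cup_\mu(B_1,T')
\]
as an oriented knot. The other orientation of $K'$ arises by exchanging the roles of the two tangles, so there is no loss in orienting $K'$ by $A$.

\subsection{The twisted double}
Glue the rotated tangle to the mirror image of the original one, and define a link $D$ by
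\[
(S^3,D)=(B_1,T')\cup_\mu-(B_1,T).
\]
The orientations match because $-(B_1,T)$ and $(B_0,A)$ have the same oriented boundary. Note that $D$ does not involve $A$.

\begin{lemma}\label{lem:amphichiral}
The link $-D$ is isotopic to $D$ if the mutation is positive, and to $D^r$ otherwise.
\end{lemma}

\begin{proof}
Reversing both orientations gives $-(S^3,D)=-(B_1,T')\cup_\mu(B_1,T)$. Listing the two balls in the opposite order replaces the gluing map by its inverse. Since $\mu^{-1}=\mu$, we obtain
\[
-(S^3,D)=(B_1,T)\cup_\mu-(B_1,T').
\]
If $T'=T$, the right side is $(S^3,D)$. If $T'=T^r$, it is $(S^3,D^r)$.
\end{proof}

\begin{lemma}\label{lem:pants}
There is a connected cobordism $F\subset[0,1]\times S^3$ from $J=K'\#-K$ to $D$ with $\chi(F)=-1$.
\end{lemma}

\begin{proof}
Write $Y=B_0\cup B_1$ and $Y'=B_0\cup_\mu B_1$ for the two copies of $S^3$. Form the pair
\[
(W,F_0)=\Big([0,1]\times\big((Y',K')\sqcup-(Y,K)\big)\Big)\ \cup\ \Big((B_0,A)\times[-1,1]\Big),
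\]
where the two ends of the last piece are attached by the identity to the copies of $(B_0,A)$ in $\{1\}\times Y'$ and in $\{1\}\times-Y$. The attaching maps are compatible with orientations, because the two copies are oppositely oriented.

Since $B_0$ is a ball, $B_0\times[-1,1]$ is a one-handle, and $W$ is the complement of three disjoint open balls in $S^4$. The incoming boundary of $(W,F_0)$ is $(Y',K')\sqcup-(Y,K)$. The outgoing boundary is
\[
(B_1,T')\ \cup_\mu\ \big((S,S\cap K)\times[-1,1]\big)\ \cup\ -(B_1,T)\ =\ (S^3,D).
\]
The surface $F_0$ consists of two annuli together with one band for each strand of $A$. Hence $\chi(F_0)=-2$.

Choose a point $a$ in the interior of $A$. Let $\zeta\subset F_0$ be the arc that runs up $[0,1]\times\{a\}$ in the first collar, across $\{a\}\times[-1,1]$, and down $[0,1]\times\{a\}$ in the second collar. Remove from $(W,F_0)$ the open product neighbourhood of $\zeta$ determined by a small ball around $a$, and call the remaining surface $F$.

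This joins two of the three deleted balls into one, so the resulting four-manifold is $[0,1]\times S^3$. The incoming boundary becomes the connected sum $(Y',K')\#-(Y,K)=(S^3,J)$, and the outgoing boundary is unchanged. The surface has been cut along a properly embedded arc, so $\chi(F)=-1$. Finally, every point of $F$ can be joined to $J$ within $F$ by moving along the interval factors. Since $J$ is connected, so is $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
Let $F$ be the cobordism of Lemma \ref{lem:pants}. Taking reversed mirror images gives a cobordism from $-J$ to $-D$. Reading it backwards gives a connected cobordism $\overline F$ from $-D$ to $-J$, with $\chi(\overline F)=-1$.

Suppose that the mutation is positive. By Lemma \ref{lem:amphichiral}, we may glue $F$ to $\overline F$ along $D=-D$. The result is a connected cobordism from $J$ to $-J$. It has Euler characteristic $-2$ and two boundary components, so it has genus one. A genus one cobordism from a knot $J_0$ to a knot $J_1$ gives a genus one surface in $B^4$ bounded by $J_0\#-J_1$. Hence $g_4(J\#J)\le1$.

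If the mutation is not positive, first reverse the orientation of $\overline F$, so that it runs from $(-D)^r=D$ to $(-J)^r$. Gluing now gives a genus one cobordism from $J$ to $(-J)^r$, and hence $g_4(J\#J^r)\le1$.
\end{proof}

\begin{remark}
The reverse is needed in the second case. Reversing one summand of $K_1\#K_2$ is a mutation, for which $J$ is concordant to $K_2^r\#-K_2$. Then $J\#J^r$ is slice, while the argument gives no information about $J\#J$.
\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Concordance homomorphisms}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Put $J=K'\#-K$, so that $\phi(J)=\phi(K')-\phi(K)$. If the mutation is positive, Theorem \ref{thm:genus} gives
\[
2\,|\phi(J)|=|\phi(J\#J)|\le g_4(J\#J)\le1.
\]
Otherwise the same computation applies to $J\#J^r$, using $\phi(J^r)=\phi(J)$. An integer of absolute value at most $\frac12$ is zero.
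\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tau}]
As recalled at the end of Section \ref{sec:curves}, the height $\tau$ takes integer values and satisfies the hypotheses of Theorem \ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:list}]
Both $\tau^\sharp$ and $\frac12s_k$ are concordance homomorphisms bounded by $g_4$, and neither depends on the orientation of the knot \cite{BS,Rasmussen-s,LS}. The invariant $s_k$ is even on knots, and $\tau^\sharp$ is an integer by work of Ghosh, Li and Wong \cite{GLW}. Theorem \ref{thm:general} therefore applies to both.

We use the following properties of $\Upsilon$ from \cite{OSS}. For each $t\in(0,1]$, the map $K\mapsto\Upsilon_K(t)$ is a concordance homomorphism with $|\Upsilon_K(t)|\le t\,g_4(K)$. It is unchanged by reversal, because it is determined by the knot Floer complex. Applying Theorem \ref{thm:general} to $\phi=\Upsilon(t)/t$ gives the stated inequality.

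The function $\Upsilon_K$ is piecewise linear with integer slopes, and $\Upsilon_K(0)=0$. If its slope jumps by $d_i$ at a point $t_i$, then $\frac12t_id_i$ is an integer. Writing $m$ for the initial slope, we have
\[
\Upsilon_K(t)=mt+\sum_{t_i<t}d_i\,(t-t_i)\ \in\ t\,\Z+2\,\Z.
\]
For $t=\frac2n$ this group is $t\,\Z$. So $\phi=\Upsilon(t)/t$ takes integer values, and is invariant under mutation.
\end{proof}

\subsection{Knots of torsion order one}
The next statement extends Petkova's description of thin complexes \cite[Lemma 7]{Petkova} to complexes that may occupy several $\delta$-gradings. The normal form provided by the curves is what removes the longer terms from the differential.

\begin{proposition}\label{prop:short}
If $\Ord(K)\le1$, then the multicurve $\bgamma_K$ in the punctured torus is determined by $\tau(K)$ and $\dim\HFKhat(K)$.
\end{proposition}

\begin{proof}
By (C2), every arc on either side of the line of pegs has length one. By (C1), there is then a homogeneous basis of $C(K)/UV$ in which the differential is $U\Phi+V\Psi$, where $\Phi$ and $\Psi$ are matrices over $\F$. Lift this basis to $C(K)$. The full differential has the form
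\[
\partial=U\Phi+V\Psi+UV\,\Theta
\]
for some matrix $\Theta$ over $\F[U,V]$. The quadratic terms of the equation $\partial^2=0$ give
\[
\Phi^2=\Psi^2=\Phi\Psi+\Psi\Phi=0.
\]
Thus $H=\HFKhat(K)$ is a graded module over the algebra $\Lambda=\F[\Phi,\Psi]/(\Phi^2,\Psi^2)$. The operator $\Phi$ raises the Alexander grading by one, and $\Psi$ lowers it by one. The groups $H_*(C(K)/V)$ and $H_*(C(K)/U)$ have rank one over $\F[U]$ and $\F[V]$ respectively, so
\begin{equation}\label{eq:ends}
\dim H_*(H,\Phi)=\dim H_*(H,\Psi)=1.
\end{equation}

If $x$ is homogeneous and $\Phi\Psi x\ne0$, then $\Lambda x$ is free. It is a graded direct summand because $\Lambda$ is self-injective. Splitting off such summands, we write $H=\Lambda^b\oplus N$, where $\Phi\Psi$ vanishes on $N$.

Let $N_1=\Phi N+\Psi N$, and choose a graded complement $N_0$. Both operators vanish on $N_1$ and send $N_0$ to $N_1$. Decomposing by Alexander grading makes $N$ a representation of a disjoint union of quivers of type $A$. It is therefore a sum of interval modules, that is, of zig-zags whose arrows alternate between $\Phi$ and $\Psi$. Each zig-zag contributes exactly two to $\dim H_*(H,\Phi)+\dim H_*(H,\Psi)$, one for each end. Free summands contribute nothing.

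By \eqref{eq:ends}, $N$ is a single zig-zag. One of its ends meets no $\Psi$-arrow and the other meets no $\Phi$-arrow. These ends lie in Alexander gradings $\tau(K)$ and $-\tau(K)$ respectively, and the grading changes monotonically by one at each step between them. Hence $\dim N=2|\tau(K)|+1$. The two ends are both sinks if $\tau(K)>0$, and both sources if $\tau(K)<0$. So $N$ is determined by $\tau(K)$, and
\[
b=\tfrac14\big(\dim\HFKhat(K)-2|\tau(K)|-1\big).
\]

The resulting basis of $C(K)/UV$ is simplified for both kinds of arrow. By (C4), the ungraded type D structure $\CFD(E_K)$, and hence $\bgamma_K$, is determined by $\tau(K)$ and $b$.
\end{proof}

In the cylinder, the zig-zag $N$ is the component that wraps around. Each copy of $\Lambda$ is a figure-eight curve enclosing two adjacent pegs. Mutation may change the heights of these figure-eights, but the heights are forgotten on projecting to the torus.

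\begin{proof}[Proof of Theorem \ref{thm:short}]
Suppose first that $K$ has unknotting number one. Then so does $K'$, by a theorem of Gordon and Luecke \cite{GL}. The torsion order is at most the unknotting number \cite{AE}, so both knots satisfy the hypothesis.

In general, Theorem \ref{thm:tau} gives $\tau(K)=\tau(K')$. Zibrowius' theorem \cite{Zibrowius} gives $\dim\HFKhat(K)=\dim\HFKhat(K')$. By Proposition \ref{prop:short}, the multicurves $\bgamma_K$ and $\bgamma_{K'}$ agree. The first equality of dimensions now follows from the pairing theorem of \cite{HRW}.

The type D structures $\CFD(E_K)$ and $\CFD(E_{K'})$ are also homotopy equivalent once gradings are forgotten. The group $\HFKhat(P(K))$ is the homology of the box tensor product of $\CFD(E_K)$ with a module that depends only on $P$ \cite[Theorem 11.19]{LOT}. This gives the second equality.
\end{proof}

\end{document}
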